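\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\OA}{OA}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
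\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Twisted traces and abelianizations in the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the rational abelianization of every term of the lower central
series, and of the Johnson filtration, of the Torelli group $\IA_n$ of a free
group, in a linear stable range. From the second term on, it is strictly larger
than the part detected by the Johnson homomorphisms, and the difference is
described by twisted traces on the enveloping algebra of a free nilpotent Lie
algebra. As a consequence we determine the Koszul module and all Chen ranks of
$\IA_n$ for $n\ge 16$. The same traces give new abelian quotients of the Johnson
subgroups of mapping class groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
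\tableofcontents

\section{Introduction}

The Johnson filtration measures how far an automorphism of a free group is from
acting trivially on nilpotent quotients. For a group $G$, write $\gamma_1G=G$
and $\gamma_{k+1}G=[\gamma_kG,G]$. If $F_n$ is free of rank $n$, the filtration
is given by
\[
J_k\coloneqq\ker\bigl\{\Aut(F_n)\longrightarrow \Aut(F_n/\gamma_{k+1}F_n)\bigr\}.
\]
Its first term is the Torelli group $\IA_n$, and one has
$[J_a,J_b]\subseteq J_{a+b}$. In particular $\gamma_k\IA_n\subseteq J_k$, and
$J_k/J_{2k}$ is an abelian quotient of $J_k$, built out of the images of the
Johnson homomorphisms of degrees $k,\dots,2k-1$. For $k=1$ this quotient is the
whole abelianization. A basic problem, both here and for mapping class groups,
is to find the abelianization of the deeper terms.

For closed surfaces the problem has been solved rationally when $k=2$.
Dimca--Papadima \cite{DP} proved that the Johnson kernel has finite first Betti
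number, Dimca--Hain--Papadima \cite{DHP} expressed its rational abelianization
as a Koszul module, and Morita--Sakasai--Suzuki \cite{MSS} computed this module
in genus at least $6$. Apart from one class related to the Casson invariant,
everything comes from the Johnson homomorphisms of degrees $2$ and $3$.

For free groups, the results we know of are finiteness theorems.
Papadima--Suciu \cite{PS12} showed that the commutator subgroup of
$\OA_n\coloneqq\IA_n/\mathrm{Inn}(F_n)$ has finite first Betti number for
$n\ge5$. Ershov--He \cite{EH} proved that $\gamma_k\IA_n$ and $J_k$ have finitely
generated abelianization when $n$ is large compared to $k$, and
Church--Ershov--Putman \cite{CEP} proved that these groups are then finitely
generated. We compute here their rational abelianizations, for all $k$.

\subsection{The rational abelianization}
Let $H\coloneqq H_1(F_n,\Q)$, and let $L=\bigoplus_{j\ge1}L_j$ be the free Lie
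algebra on $H$. For each divisor $e$ of $k$, consider the graded subalgebra
\[
\n_{k,e}\coloneqq L_e\oplus L_{2e}\oplus\cdots\oplus L_k
\]
of the free nilpotent Lie algebra $L/L_{>k}$. Its enveloping algebra inherits a
grading, with $L_j$ in degree $j$, and we set
\[
C_{k,e}\coloneqq\Bigl(U(\n_{k,e})\big/\bigl[U(\n_{k,e}),U(\n_{k,e})\bigr]\Bigr)_{2k},
\]
where we divide by the linear span of commutators. Since $\n_{k,k}=L_k$ is
abelian, $C_{k,k}=\Sym^2L_k$. Let $\varphi$ be Euler's function.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $n\ge 8k$, and let $G$ be $\IA_n$ or $\OA_n$. There is an exact
sequence of $\Aut(F_n)$-modules
\[
0\longrightarrow\bigoplus_{e\mid k,\ e>1}C_{k,e}^{\oplus\varphi(e)}
\longrightarrow H_1(\gamma_kG,\Q)\longrightarrow
(\gamma_kG/\gamma_{2k}G)\otimes\Q\longrightarrow0 .
\]
Moreover, the inclusion $\gamma_k\IA_n\subseteq J_k$ induces an isomorphism on
$H_1(-,\Q)$.
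\end{theorem}

The term on the right is also explicit. It has a filtration with one quotient
for each $k\le d<2k$. For $\IA_n$ this quotient is the kernel $\g_d$ of the
contraction from $\Hom(H,L_{d+1})$ onto the space of cyclic words of length $d$,
and for $\OA_n$ it is $\g_d/L_d$. The term on the left always contains
$\Sym^2L_k$, and is a sum of $k-1$ copies of it when $k$ is prime. Thus, in this
range, the Johnson homomorphisms of degrees $k,\dots,2k-1$ never detect all of
$H_1(J_k,\Q)$.

\subsection{Koszul modules and Chen ranks}
The Chen ranks of a finitely generated group $G$ are the numbers
$\theta_q(G)\coloneqq\rank\gamma_q(G/G'')/\gamma_{q+1}(G/G'')$. They are bounded
by the Hilbert function of the Koszul module $W(G)$, which may be defined as
$\h'/\h''$, where $\h$ is the rational holonomy Lie algebra of $G$ and $W_q(G)$
is the part of degree $q+2$; see \cite{PS04}, and \cite{Fa,Su} for recent
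accounts. The vanishing theorem of Aprodu--Farkas--Papadima--Raicu--Weyman
\cite{AFPRW}, together with the vanishing of resonance proved in \cite{PS12},
shows that $W_q(\OA_n)=0$ from a degree which is cubic in $n$. The case $k=2$ of
our computation gives the exact answer.

\begin{corollary}\label{cor:chen}
Let $n\ge16$, and let $G$ be $\IA_n$ or $\OA_n$. Then
\[
W_2(G)\cong\Sym^2\bigl(\textstyle\bigwedge^2H\bigr)
\qquad\text{and}\qquad W_q(G)=0\ \text{ for }q\ge3,
\]
and $\theta_{q+2}(G)=\dim W_q(G)$ for all $q\ge0$. The non-zero Chen ranks of
$\IA_n$ are
\begin{align*}
\theta_1&=\frac{n^2(n-1)}2, &
\theta_2&=\frac{n^2(n^2-1)}3-\frac{n(n+1)}2,\\
\theta_3&=\frac{n^3(n^2-1)}4-\frac{n(n^2+2)}3, &
\theta_4&=\frac{n(n-1)(n^2-n+2)}8 .
\end{align*}
\end{corollary}

\subsection{Mapping class groups}
The mapping class group of a surface of genus $g$ with one boundary component
embeds in $\Aut(F_{2g})$. Let $M_k$ be its intersection with $J_k$. The result of
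\cite{MSS} might lead one to expect that $H_1(M_k,\Q)$ differs from
$(M_k/M_{2k})\otimes\Q$ only by a few classes of Casson type. This fails for
every $k\ge3$.

\begin{theorem}\label{thm:surface}
Let $k\ge3$ and $g\ge2k+2$, and let $r$ be the dimension of the degree $k$ part
of the free Lie algebra on $g$ generators. Then the kernel of
\[
H_1(M_k,\Q)\longrightarrow(M_k/M_{2k})\otimes\Q
\]
has dimension at least $\binom{r+1}2$.
\end{theorem}

For surfaces we obtain only this lower bound. We do not treat torsion, nor free
groups of small rank.

The new classes are constructed in Section~\ref{sec:traces}. The traces of
Morita \cite{Mo}, Satoh \cite{Sa} and Enomoto--Satoh \cite{ES} contract a
derivation to a tensor and then make it invariant under cyclic rotation. We keep
the same contraction, but project to the other eigenspaces of the rotation. To
show that there are no further classes, we analyze the holonomy Lie algebra of
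$\IA_n$ in Section~\ref{sec:holonomy}, encoding equivariant maps by trivalent
graphs in the manner of Kontsevich \cite{Ko} and Kawazumi--Morita \cite{KM}. This
gives in passing the stable rational injectivity of the Johnson homomorphism on
the lower central series, a question studied in \cite{Da}. That statement is
closely related to Dotsenko's work on wheeled operads \cite{Do} and to Katada's
on the Albanese homology of $\IA_n$ \cite{Kat}, and we claim no priority for it.
Sections~\ref{sec:brackets} and~\ref{sec:groups} contain the proofs of
Theorem~\ref{thm:main} and Corollary~\ref{cor:chen}, and
Section~\ref{sec:surfaces} that of Theorem~\ref{thm:surface}.

\section{Derivations and twisted traces}\label{sec:traces}

\subsection{The Johnson homomorphism}
Fix a basis $x_1,\dots,x_n$ of $H$, with $n\geq 4$, and view $L$ inside the
tensor algebra $T=\bigoplus T_d$ of $H$. We identify
$\Der_d\coloneqq\Hom(H,L_{d+1})$ with the space of derivations of $L$ of degree
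$d$, and extend these derivations to $T$. Set $V\coloneqq\Der_1$, and let
$\g=\bigoplus_{d\geq 1}\g_d$ be the Lie algebra of derivations generated by $V$.

The Johnson homomorphisms embed $J_d/J_{d+1}$ in $\Der_d$, compatibly with
brackets and with the action of $\Aut(F_n)$. Writing
$\gr_dG\coloneqq(\gamma_dG/\gamma_{d+1}G)\otimes\Q$, we obtain maps
$\gr_d\IA_n\to\Der_d$. Recall that $\IA_n$ is finitely generated, by a theorem of
Magnus. We shall use the following known results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item\label{k1} The map $\gr_1\IA_n\to V$ is an isomorphism
\textup{(}see \cite{Kaw}\textup{)}, and the map $\gr_2\IA_n\to\Der_2$ is
injective \textup{(}Pettet \cite{Pe}\textup{)}.
\item\label{k2} If $k\geq 2$ and $n\ge8k-4$, the group
$\IA_n/[\gamma_k\IA_n,\gamma_k\IA_n]$ is nilpotent
\textup{(}Ershov--He \cite{EH}\textup{)}.
\item\label{k3} If $d\ge2$ and $n\ge d+2$, contraction identifies $\Der_d/\g_d$
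with the space $T_d/[T,T]_d$ of cyclic words \textup{(}Satoh \cite{Sa}\textup{)}.
\end{enumerate}
\end{theorem}

Part \eqref{k3} is needed only to make the spaces $\g_d$ explicit. Let
$K\subseteq\bigwedge^2V$ be the kernel of the bracket $\bigwedge^2V\to\Der_2$. By
part \eqref{k1}, the holonomy Lie algebra of $\IA_n$ is the quotient $\h$ of the
free Lie algebra on $V$ by the ideal generated by $K$, and we have surjections
\begin{equation}\label{eq:surj}
\h\longrightarrow\gr\IA_n\longrightarrow\g .
\end{equation}
Their composite $\tau$ is $\GL(H)$-equivariant, and is bijective in degrees $1$
and $2$.

\subsection{The contraction}
Every $w\in T_{d+1}$ can be written uniquely as $w=\sum_i(\partial_iw)x_i$. We
define the $\GL(H)$-equivariant map
\[
\Phi\colon\Der_d\longrightarrow T_d,\qquad
\Phi(D)\coloneqq\sum_i\partial_i(Dx_i).
\]
Setting $D_{ij}\coloneqq\partial_j(Dx_i)$, the Leibniz rule gives
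\begin{equation}\label{eq:cocycle}
\Phi([D,E])=D(\Phi E)-E(\Phi D)+\sum_{i,j}(E_{ij}D_{ji}-D_{ji}E_{ij}).
\end{equation}
Let $t$ be the rotation of $T_d$ given by $t(wx)=xw$ for $x\in H$. Then
$[T,T]_d=(1-t)T_d$, and $[T_a,T_b]=(1-t^a)T_d$ whenever $a+b=d$.

Let $\ad\colon T\to\End(L)$ be the algebra homomorphism extending the adjoint
action of $H$. Given a non-empty word $w$ in distinct letters, all different from
$x_i$ and $x_j$, we denote by $P^i_j(w)$ the derivation
\[
x_i\longmapsto\ad(w)x_j,\qquad x_s\longmapsto0\quad(s\ne i).
\]
Note that $\partial_j(\ad(w)x_j)=w$. If $i,j,l$ are distinct and do not occur in
the word $uv$, whose letters are distinct, then
\begin{align}
[P^l_j(v),P^i_l(u)]&=P^i_j(uv),\label{eq:path}\\
[P^j_i(v),P^i_j(u)]&=P^i_i(uv)-P^j_j(vu).\label{eq:wheel}
\end{align}
The image of \eqref{eq:wheel} under $\Phi$ is $uv-vu$. By \eqref{eq:path}, the
derivation $P^i_j(w)$ lies in $\g$ as soon as $i\ne j$ and $w$ has length at most
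$n-3$.

A $\GL(H)$-stable subspace of $T_d$ is stable under $\End(H)$, by Zariski
density. Hence, if it contains an expression in distinct letters, it contains
all expressions obtained by substituting vectors of $H$ for these letters. We
use this remark without further mention.

\begin{lemma}\label{lem:image}
Let $d=a+b$ with $a,b\ge1$, and let $n\ge d+2$. Then
$\Phi([\g_a,\g_b])\supseteq(1-t^a)T_d$ and $\Phi(\g_d)=(1-t)T_d$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:wheel}, and for $a=1$ it gives one
inclusion in the second claim. For the other, apply \eqref{eq:cocycle} to
$D\in\g_1$ and $E\in\g_{d-1}$. Derivations of positive degree preserve $[T,T]$
and send $H$ into $L_{\ge2}\subseteq[T,T]$. By induction on $d$, all three terms
lie in $[T,T]$.
\end{proof}

\subsection{Twisted traces}
Fix $k\ge2$, and let $I\subseteq T$ be the two-sided ideal generated by
$L_{k+1}$, so that $T/I=U(L/L_{>k})$.

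\begin{definition}
For $\zeta\in\C$ with $\zeta^k=1$, we set
\[
C_\zeta(H)\coloneqq
(T_{2k}\otimes\C)\big/\bigl(I_{2k}\otimes\C+(t-\zeta)(T_{2k}\otimes\C)\bigr).
\]
The \emph{twisted trace} $\Phi_\zeta\colon\Der_{2k}\otimes\C\to C_\zeta(H)$ is
the map induced by $\Phi$.
\end{definition}

\begin{lemma}\label{lem:vanish}
The map $\Phi_\zeta$ vanishes on $[\Der_k,\Der_k]$.
\end{lemma}

\begin{proof}
If $D,E\in\Der_k$, the first two terms on the right of \eqref{eq:cocycle} lie in
$I$. The last one lies in $(1-t^k)T_{2k}$, and $t-\zeta$ divides $1-t^k$.
\end{proof}

\begin{proposition}\label{prop:twisted}
If $\zeta$ has order $e$, there is a $\GL(H)$-equivariant isomorphism
$C_\zeta(H)\cong C_{k,e}\otimes\C$.
\end{proposition}

\begin{proof}
Put $\n\coloneqq(L/L_{>k})\otimes\C$, and let $\sigma$ be the automorphism of
$\n$ acting by $\zeta^j$ in degree $j$. Its fixed subalgebra is
$\n_0\coloneqq\n_{k,e}\otimes\C$. Let $U_\sigma$ be the space $U(\n)$, with the
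action of $\n$ given by
\[
y\cdot w\coloneqq yw-w\sigma(y).
\]
Since $\n$ is generated in degree one, $C_\zeta(H)$ is the degree $2k$ part of
the space of coinvariants $H_0(\n,U_\sigma)$.

The subspace $U_0\coloneqq U(\n_0)$ of $U_\sigma$ is an $\n_0$-submodule, on
which the action is the adjoint one. We thus have a map of graded $\n$-modules
\begin{equation}\label{eq:induced}
U(\n)\otimes_{U(\n_0)}U_0\longrightarrow U_\sigma .
\end{equation}
Choose an ordered homogeneous basis of the sum of the $L_j$ with $j\le k$ and
$e\nmid j$. By the Poincar\'e--Birkhoff--Witt theorem, the source of
\eqref{eq:induced} has a basis consisting of the tensors
$y_1\cdots y_s\otimes b$, where $y_1\le\dots\le y_s$ belong to the chosen basis
and $b$ is an ordered monomial in a basis of $\n_0$. Such a tensor is sent to
\[
\prod_{i=1}^s\bigl(1-\zeta^{\deg y_i}\bigr)\,y_1\cdots y_s\,b
\]
plus products of fewer elements of $\n$. The coefficient is non-zero, so
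\eqref{eq:induced} is an isomorphism. Taking coinvariants, we get
$H_0(\n,U_\sigma)\cong H_0(\n_0,U_0)=U_0/[U_0,U_0]$. All these maps are
equivariant.
\end{proof}

\begin{example}\label{ex:wick}
For $k=2$ and $\zeta=-1$, the projection onto
$C_{-1}(H)\cong\Sym^2(\bigwedge^2H)\otimes\C$ is, up to a scalar,
\[
abcd\longmapsto(a\wedge b)(c\wedge d)+(a\wedge c)(b\wedge d)+(a\wedge d)(b\wedge c).
\]
One checks directly that this expression changes sign under $t$ and vanishes on
$[[a,b],c]\,d$.
\end{example}

\section{The holonomy Lie algebra in the stable range}\label{sec:holonomy}

Throughout this section $d\ge2$ and $n\ge3d$. All representations of $\GL(H)$
that occur are algebraic and finite-dimensional, hence semisimple.

\subsection{Lie algebras of graphs}
To a finite graph $\Gamma$ one associates the Lie algebra generated by its
vertices, with the relations $[u,v]=0$ for non-adjacent vertices $u,v$. Loops and
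multiplicities of edges play no role here. Let $\Lie(\Gamma)$ be the span of the
iterated brackets in which each vertex appears exactly once. The next lemma is a
standard deletion--contraction argument.

\begin{lemma}\label{lem:graph}\leavevmode
\begin{enumerate}
\item\label{g1} If $\Gamma$ is disconnected, then $\Lie(\Gamma)=0$.
\item\label{g2} If removing the edge $uv$ disconnects $\Gamma$, then
$\Lie(\Gamma)$ is spanned by brackets of the form
$\ad(w_1)\cdots\ad(w_s)[u,v]$, where the $w_i$ are the other vertices.
\item\label{g3} We have $\dim\Lie(\Gamma)\le1$ if $\Gamma$ is a path, and
$\dim\Lie(\Gamma)\le c-1$ if $\Gamma$ is a cycle of length $c\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie algebra of a disjoint union is a direct product, which gives \eqref{g1}.
For the rest we may assume that $\Gamma$ is simple. Deleting an edge $uv$ amounts
to dividing by the ideal generated by $[u,v]$. The part of this ideal lying in
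$\Lie(\Gamma)$ is spanned by the brackets in \eqref{g2}. A vertex adjacent to
neither $u$ nor $v$ commutes with $[u,v]$, so we have an exact sequence
\[
\Lie(\Gamma/uv)\longrightarrow\Lie(\Gamma)\longrightarrow
\Lie(\Gamma\setminus uv)\longrightarrow0 .
\]
Now \eqref{g2} follows from \eqref{g1}, and \eqref{g3} follows by induction.
\end{proof}

\subsection{Generic monomials}
Let $H^{p,q}\coloneqq H^{\otimes p}\otimes(H^\vee)^{\otimes q}$. We denote by
$H^{[p,q]}$ its quotient by the images of all the maps
$H^{p-1,q-1}\to H^{p,q}$ that insert the tensor $\sum_ix_i\otimes x_i^\vee$. An
irreducible constituent of $H^{p,q}$ occurs in $H^{[p,q]}$ or in $H^{p-1,q-1}$.
Since $V$ is a quotient of $H^{2,1}$, iterated brackets give a surjection
\begin{equation}\label{eq:cover}
H^{2d,d}\longrightarrow V^{\otimes d}\longrightarrow\h_d .
\end{equation}
We deduce from semisimplicity that
\begin{equation}\label{eq:separate}
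\parbox{0.8\textwidth}{\itshape the equivariant maps to the spaces $H^{[d+q,q]}$,
for $0\le q\le d$, separate the points of every quotient representation of
$\h_d$.}
\end{equation}

Fix $0\le q\le d$ and put $p=d+q$. Let $\varepsilon\colon H^{[p,q]}\to\Q$ be the
coefficient of
\[
x_1\otimes\cdots\otimes x_p\otimes x_{p+1}^\vee\otimes\cdots\otimes x_{p+q}^\vee .
\]
This is well defined, because every basis tensor appearing in an insertion has a
repeated index.

Let $E^i_{jl}\in V$ be the derivation sending $x_i$ to $[x_j,x_l]$ and the other
basis vectors to $0$. A \emph{family of type $q$} is a set of $d$ such
derivations in which
\begin{itemize}
\item each of $1,\dots,p$ occurs exactly once, as a lower index;
\item each of $p+1,\dots,p+q$ occurs exactly once, as an upper index;
\item every other index that occurs does so exactly once as an upper index and
exactly once as a lower index.
\end{itemize}
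There are $d-q$ indices of the last kind, which we call \emph{internal}. They are
the edges of a graph $\Gamma$, possibly with loops or double edges, whose
vertices are the members of the family. A \emph{monomial of type $q$} is an
iterated bracket, taken in $\h$, of all the members of such a family, each used
once. Non-adjacent members commute in $\g$, hence also in $\h$. The monomials of
a given family therefore span a quotient of $\Lie(\Gamma)$.

Let $N_q$ be the span in $\h_d$ of the monomials of type $q$, divided by the
differences of monomials obtained from each other by renaming the internal
indices.

\begin{lemma}\label{lem:test}
For every equivariant map $f\colon\h_d\to H^{[p,q]}$, the functional
$\varepsilon f$ descends to $N_q$. If it vanishes on $N_q$, then $f=0$.
\end{lemma}

\begin{proof}
A renaming is realized by a permutation matrix fixing $x_1,\dots,x_{p+q}$, and
$\varepsilon$ is invariant under such matrices. This proves the first claim.

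Compose $f$ with \eqref{eq:cover}, and lift the result to an equivariant map
$H^{2d,d}\to H^{p,q}$. By the first fundamental theorem of invariant theory, the
lift is a linear combination of maps built from contractions, permutations and
insertions. Those involving an insertion vanish in $H^{[p,q]}$. Each remaining
map $\delta$ contracts $d-q$ pairs of factors and permutes the others.

Given such a $\delta$, form a basis tensor $v_\delta\in H^{2d,d}$ as follows.
Label the contracted pairs by distinct indices larger than $p+q$, and label each
other factor by the position to which $\delta$ sends it. This uses $2d+q\le n$
indices. Then $\varepsilon\delta(v_\delta)=1$, while
$\varepsilon\delta'(v_\delta)=0$ for $\delta'\ne\delta$. The image of $v_\delta$
in $\h_d$ is a monomial of type $q$. So if $\varepsilon f$ vanishes on $N_q$, the
coefficient of every $\delta$ is zero.
\end{proof}

\begin{lemma}\label{lem:span}
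We have $N_q=0$ for $q\ge2$. Furthermore,
\[
\dim N_1\le d!\qquad\text{and}\qquad\dim N_0\le d!-(d-1)!.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:graph}\eqref{g1}, only connected graphs contribute. Since
$\Gamma$ has $d$ vertices and $d-q$ edges, this forces $q\le1$.

If $q=1$, then $\Gamma$ is a tree, and we define its \emph{spine} to be the path
from the member with upper index $d+2$ to the member with lower index $d+1$. We
count these two indices as belonging to the spine. If $q=0$, the spine is the
unique cycle of $\Gamma$. In both cases, every member on the spine can be written
up to sign as $E^i_{ac}$, where $i$ and $c$ belong to the spine and $a$ does not.

We claim that $N_q$ is spanned by monomials of families whose spine contains all
$d$ members. If the spine is shorter, there is a member $E^i_{ac}$ on it joined
to a member $E^a_{bb'}$ off it. Removing the edge $a$ disconnects $\Gamma$, so by
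Lemma~\ref{lem:graph}\eqref{g2} we need only consider monomials whose innermost
bracket is
\[
B\coloneqq[E^a_{bb'},E^i_{ac}]=P^i_c(x_bx_{b'})-P^i_c(x_{b'}x_b).
\]
We may compute with $B$ in $\g_2$, since $\h_2=\g_2$. If $i\ne c$, then
\eqref{eq:path} gives
\[
B=[E^a_{b'c},E^i_{ba}]-[E^a_{bc},E^i_{b'a}].
\]
If $i=c$, the spine is a loop, and $i$ occurs in no other member. For $r\ne s$
put
\[
B_{rs}\coloneqq[E^s_{b'r},E^r_{bs}]=P^r_r(x_bx_{b'})-P^s_s(x_{b'}x_b).
\]
The family uses $2d<n$ indices, so we may choose an unused index $l$, and then
$B=B_{ia}-B_{la}+B_{li}$. In either case our monomial becomes a combination of
monomials of type $q$ with a longer spine. This proves the claim.

Up to signs and renaming, there are $d!$ families of type $1$ with full spine,
one for each ordering of $1,\dots,d$. There are $(d-1)!$ such families of type
$0$, one for each cyclic ordering. By Lemma~\ref{lem:graph}\eqref{g3}, each
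contributes at most $1$, respectively $d-1$, to the dimension.
\end{proof}

\subsection{Equivariant maps and injectivity}
Let $\pi_1\colon\Der_d\to H^{[d+1,1]}$ be induced by the inclusion
$\Der_d\subseteq H^{d+1,1}$, and let $\pi_0\coloneqq\Phi\colon\Der_d\to H^{[d,0]}$.

\begin{proposition}\label{prop:maps}
Let $f\colon\h_d\to H^{[d+q,q]}$ be an equivariant map.
\begin{enumerate}
\item If $q\ge2$, then $f=0$.
\item If $q\le1$, then $f$ factors through $\pi_q\tau$.
\item If $q=1$ and $f$ vanishes on $[\h_a,\h_b]$ for some $a,b\ge1$ with
$a+b=d$, then $f=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemmas~\ref{lem:test} and~\ref{lem:span}.

Let $q\le1$, and let $Y_q\subseteq H^{[p,q]}$ be the weight space of weight
$(1^p,(-1)^q,0,\dots,0)$. It has a basis of tensors, permuted simply transitively
by the symmetric group $S_p$ acting on the factors. Renaming internal indices
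acts trivially on $Y_q$, so $\pi_q\tau$ induces a map $N_q\to Y_q$.

We claim that this map is injective. Let $w$ run through the $d!$ words that
contain each of $x_1,\dots,x_d$ once. For $q=1$, repeated use of \eqref{eq:path}
shows that $P^{d+2}_{d+1}(w)=\tau(m_w)$ for a monomial $m_w$ of type $1$, which
can be chosen in $[\h_a,\h_b]$. The images of the $m_w$ in $Y_1$ are linearly
independent, because $\partial_{d+1}(\ad(w)x_{d+1})=w$. For $q=0$, formulas
\eqref{eq:path} and \eqref{eq:wheel} show that the image of $N_0$ contains all
the elements $(1-t)w$, and these span a space of dimension $d!-(d-1)!$. The claim
now follows from Lemma~\ref{lem:span}. We also see that the $m_w$ form a basis
of $N_1$, which by Lemma~\ref{lem:test} proves (3).

By the claim, the functional $\varepsilon f$ on $N_q$ is the pull-back of a
functional on $Y_q$. Every functional on $Y_q$ has the form $\varepsilon s$, with
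$s\in\Q[S_p]$. Applying Lemma~\ref{lem:test} to $f-s\pi_q\tau$, we get
$f=s\pi_q\tau$, which proves (2).
\end{proof}

Every $f$ as above vanishes on $\ker\tau$. In view of \eqref{eq:separate}, we
obtain the following.

\begin{corollary}\label{cor:inj}
For $n\ge3d$, both maps in \eqref{eq:surj} are isomorphisms in degree $d$.
\end{corollary}

\section{Brackets in the Johnson image}\label{sec:brackets}

We now compute the quotients of $\g$ that govern the abelianizations. The first
step shows that they can be read off from the contraction.

\begin{lemma}\label{lem:reduce}
Let $d=a+b$ with $a,b\ge1$, and let $n\ge3d$. Then $\Phi$ induces an isomorphism
\[
\g_d/[\g_a,\g_b]\cong(1-t)T_d\big/\Phi([\g_a,\g_b]).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:image}, it is enough to show that
$\g_d\cap\ker\Phi\subseteq[\g_a,\g_b]$. By Proposition~\ref{prop:maps}, an
equivariant map $\g_d/[\g_a,\g_b]\to H^{[d+q,q]}$ is zero if $q\ge1$, and kills
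the image of $\g_d\cap\ker\Phi$ if $q=0$. We conclude by \eqref{eq:separate}.
\end{proof}

\begin{theorem}\label{thm:lie}
Let $k\ge2$ and $n\ge6k+3$. Then
\begin{enumerate}
\item\label{l1} $\g_{2k+1}=[\g_k,\g_{k+1}]$;
\item\label{l2} $\g_{2k}/[\g_k,\g_k]\cong
\bigoplus_{e\mid k,\,e>1}C_{k,e}^{\oplus\varphi(e)}$ as representations of
$\GL(H)$;
\item\label{l3} $\ad(L_{2k})\subseteq[\g_k,\g_k]$.
\end{enumerate}
\end{theorem}

\begin{proof}
On $T_{2k+1}$ the operators $t^k$ and $t$ generate the same group, so $1-t^k$ and
$1-t$ have the same image. Part \eqref{l1} follows from Lemmas~\ref{lem:image}
and~\ref{lem:reduce}.

For \eqref{l2}, put $R\coloneqq\Phi([\g_k,\g_k])$ and
\[
S\coloneqq(1-t^k)T_{2k}+\sum_{a\in\Z}t^a(L_{k+1}T_{k-1}).
\]
Thus $S$ is the smallest $t$-stable subspace containing $(1-t^k)T_{2k}$ and
$I_{2k}$. Since $t$ has finite order, $S\cap(1-t)T_{2k}=(1-t)S$. We claim that
\begin{equation}\label{eq:R}
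R=S\cap(1-t)T_{2k}.
\end{equation}
The inclusion from left to right follows from \eqref{eq:cocycle} and
Lemma~\ref{lem:image}. The same lemma gives $(1-t^k)T_{2k}\subseteq R$. It
remains to prove that
\begin{equation}\label{eq:rot}
(1-t)t^ay\in R\qquad\text{for all }y\in L_{k+1}T_{k-1}\text{ and }a\in\Z .
\end{equation}

Suppose first that $0\le a\le k-2$. Take a word $ux_jv$ of length $k$ in distinct
letters, where $u$ has length $a$; then $v$ is non-empty. Take also a Lie
monomial $\ell\in L_{k+1}$ in $k+1$ distinct further letters. Let $D$ be the
derivation sending $x_j$ to $\ell$ and the other letters to $0$. It is a
combination of derivations $P^j_i(w)$ with $i\neq j$, so $D\in\g_k$, and
$\Phi D=0$. Using two more indices, \eqref{eq:wheel} provides $E\in\g_k$ which
kills the letters of $\ell$ and satisfies $\Phi E=(1-t)(ux_jv)$. The last sum in
\eqref{eq:cocycle} then vanishes, and since $v$ is non-empty we get
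\[
\Phi([D,E])=D(\Phi E)=(1-t)(u\ell v)=(1-t)t^a(\ell vu).
\]
This proves \eqref{eq:rot} for $0\le a\le k-2$. The identity
$\sum_{a=0}^{k-1}(1-t)t^a=1-t^k$ gives it for $a=k-1$. It then holds for all $a$,
because $t^k$ acts trivially modulo $(1-t^k)T_{2k}$. This establishes
\eqref{eq:R}.

By Lemma~\ref{lem:reduce} and \eqref{eq:R}, we have
$\g_{2k}/[\g_k,\g_k]\cong(1-t)(T_{2k}/S)$. The eigenvalues of $t$ on
$(T_{2k}/S)\otimes\C$ are $k$-th roots of unity, and the eigenspace for $\zeta$
is isomorphic to $C_\zeta(H)$. Hence the twisted traces give an isomorphism
\[
\bigl(\g_{2k}/[\g_k,\g_k]\bigr)\otimes\C\cong
\bigoplus_{\zeta^k=1,\ \zeta\ne1}C_\zeta(H).
\]
Part \eqref{l2} follows from Proposition~\ref{prop:twisted}, since two
finite-dimensional representations over $\Q$ that become isomorphic over $\C$
are isomorphic.

Finally, let $\ell\in L_{2k}$. The inner derivation $\ad(\ell)$ lies in
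$\g_{2k}$, and $\Phi(\ad\ell)=n\ell-t\ell$. This element belongs to $S$, as
$\ell\in I$. By Lemma~\ref{lem:image} and \eqref{eq:R} it belongs to $R$, and
Lemma~\ref{lem:reduce} yields \eqref{l3}.
\end{proof}

\section{Abelianizations and Chen ranks}\label{sec:groups}

\subsection{From Lie algebras to groups}
Because the vanishing in Theorem~\ref{thm:lie}\eqref{l1} occurs already in degree
$2k+1$, no formality is needed to pass to the group.

\begin{lemma}\label{lem:group}
Let $G$ be a finitely generated group. Assume that $G/[\gamma_kG,\gamma_kG]$ is
nilpotent and that $\gr_{2k+1}G=[\gr_kG,\gr_{k+1}G]$. Then there is a natural
exact sequence
\[
0\longrightarrow\gr_{2k}G/[\gr_kG,\gr_kG]\longrightarrow H_1(\gamma_kG,\Q)
\longrightarrow(\gamma_kG/\gamma_{2k}G)\otimes\Q\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Put $Q\coloneqq G/[\gamma_kG,\gamma_kG]$, so that $H_1(\gamma_kG,\Z)=\gamma_kQ$.
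The second assumption gives $\gr_{2k+1}Q=0$. As $\gr Q$ is generated in degree
one, $\gr_dQ=0$ for all $d>2k$. Since $Q$ is finitely generated and nilpotent,
$\gamma_{2k+1}Q$ is finite. Therefore $\gamma_{2k}Q\otimes\Q=\gr_{2k}Q$.

The subgroup $[\gamma_kG,\gamma_kG]$ is contained in $\gamma_{2k}G$, and its image
in $\gr_{2k}G$ spans $[\gr_kG,\gr_kG]$. It follows that
$\gamma_kQ/\gamma_{2k}Q=\gamma_kG/\gamma_{2k}G$ and
$\gr_{2k}Q=\gr_{2k}G/[\gr_kG,\gr_kG]$, as required.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $n\ge8k\ge6k+3$, Corollary~\ref{cor:inj} identifies $\gr_d\IA_n$ with
$\g_d$ for $d\le2k+1$. The exact sequence for $\IA_n$ follows from
Theorem~\ref{thm:known}\eqref{k2}, Theorem~\ref{thm:lie} and
Lemma~\ref{lem:group}.

Next, identify $F_n$ with $\mathrm{Inn}(F_n)$. The Johnson homomorphism restricts
on $\gamma_dF_n/\gamma_{d+1}F_n$ to the adjoint map, which is injective because
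$L$ has trivial center. Hence $F_n\cap J_d=\gamma_dF_n$, and a fortiori
$F_n\cap\gamma_d\IA_n=\gamma_dF_n$. It follows that
\begin{equation}\label{eq:outer}
\gr_d\OA_n=\g_d/\ad(L_d)\qquad\text{for }d\le2k+1 .
\end{equation}
The assumptions of Lemma~\ref{lem:group} pass to quotients, and by
Theorem~\ref{thm:lie}\eqref{l3} the left-hand term of the sequence is the same
for $\OA_n$ as for $\IA_n$.

For the last assertion, write $\gamma_d$ for $\gamma_d\IA_n$. For $d\le k$, the
finitely generated abelian group $(\gamma_d\cap J_{d+1})/\gamma_{d+1}$ is finite,
by Corollary~\ref{cor:inj}. By induction on $d$, the subgroup $\gamma_k$ has
finite index in $J_k$. Let $\overline Q$ be the quotient of the nilpotent group
$\IA_n/[\gamma_k,\gamma_k]$ by its torsion subgroup, which is finite, and let
$\overline\gamma\subseteq\overline J$ be the images of $\gamma_k$ and $J_k$ in
$\overline Q$. The group $\overline J$ is torsion-free, nilpotent and virtually
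abelian, hence abelian. Therefore
\[
H_1(J_k,\Q)=\overline J\otimes\Q=\overline\gamma\otimes\Q=H_1(\gamma_k,\Q).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chen}]
The holonomy Lie algebra of $\IA_n$ is $\h$. By \eqref{eq:outer} in degrees $1$
and $2$, that of $\OA_n$ is the quotient of $\h$ by the ideal generated by
$\ad(H)$. In both cases it agrees with $\gr G$ in degrees at most $5$, by
Corollary~\ref{cor:inj} and \eqref{eq:outer}. Theorem~\ref{thm:lie} with $k=2$
now gives
\[
W_0(G)=\gr_2G,\quad W_1(G)=\gr_3G,\quad
W_2(G)=\gr_4G/[\gr_2G,\gr_2G]\cong\Sym^2L_2,
\]
and $W_3(G)=0$. The module $W(G)$ is generated in degree $0$, so it also vanishes
in all higher degrees. As in the proof of Lemma~\ref{lem:group}, these spaces are
the graded pieces of $G/G''$ in degrees at least $2$.

The numerical values follow from Theorem~\ref{thm:known}\eqref{k3}. Indeed,
$\dim L_3=(n^3-n)/3$ and $\dim L_4=(n^4-n^2)/4$, while the numbers of cyclic
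words of length $2$ and $3$ are $n(n+1)/2$ and $n(n^2+2)/3$.
\end{proof}

\section{Mapping class groups}\label{sec:surfaces}

We now take for $H$ the first rational homology of the surface, with symplectic
basis $x_1,\dots,x_g,y_1,\dots,y_g$, and we set
$\omega\coloneqq\sum_i[x_i,y_i]$. Let $\m_d\subseteq\Der_d$ be the span of the
image of $M_d/M_{d+1}$. Then $\m=\bigoplus\m_d$ is a Lie algebra, and by a theorem
of Johnson \cite{Jo}, the space $\m_1\cong\bigwedge^3H$ consists of all
derivations of degree one that kill $\omega$.

Let $A\subseteq H$ be the span of $x_1,\dots,x_g$. We write $T(A)$, $\Der_d(A)$
and $\g(A)$ for the objects of Section~\ref{sec:traces} attached to $A$. Let
$\rho$ be the linear map that reverses words.

\begin{lemma}\label{lem:double}
For every $D\in\g_d(A)$ there exists $\widetilde D\in\m_d$ such that
\[
\Phi(\widetilde D)=\Phi(D)-(-1)^d\rho\,\Phi(D).
\]
\end{lemma}

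\begin{proof}
Given $D\in\Der_d(A)$, consider the extensions of $D$ of the form
\[
\widetilde Dy_i=-\sum_j\ad(u_{ij})y_j,\qquad u_{ij}\in T(A).
\]
For such an extension,
\[
\widetilde D\omega=\sum_j\ad\Bigl(Dx_j-\sum_ix_iu_{ij}\Bigr)y_j .
\]
So exactly one of them kills $\omega$, namely the one with
$Dx_j=\sum_ix_iu_{ij}$. The bracket of two such extensions is again of this form.
By uniqueness, $D\mapsto\widetilde D$ is a homomorphism of graded Lie algebras.
It sends $\Der_1(A)$ into $\m_1$, hence $\g(A)$ into $\m$.

We have $\Phi(\widetilde D)=\Phi(D)-\sum_iu_{ii}$. Reversal acts on $L_{d+1}$ as
multiplication by $(-1)^d$, so $u_{ii}=(-1)^d\rho\,\partial_i(Dx_i)$. The formula
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
The kernel in question is $(M_{2k}/[M_k,M_k])\otimes\Q$, and it surjects onto
$\m_{2k}/[\m_k,\m_k]$. Let $\zeta$ be a primitive $k$-th root of unity. By
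Lemma~\ref{lem:vanish}, it suffices to show that
$\Phi_\zeta(\m_{2k}\otimes\C)$ has dimension at least $\binom{r+1}2$.

The construction of $C_\zeta$ is functorial and $A$ is a direct summand of $H$,
so $C_\zeta(A)$ embeds in $C_\zeta(H)$. By Proposition~\ref{prop:twisted} it has
dimension $\binom{r+1}2$. Every class in $C_\zeta(A)$ has a representative
$w\in T_{2k}(A)\otimes\C$ with $tw=\zeta w$. Since $\zeta\ne1$ and $g\ge2k+2$,
Lemma~\ref{lem:image} shows that $w=\Phi(D)$ for some
$D\in\g_{2k}(A)\otimes\C$. By Lemma~\ref{lem:double},
\[
\Phi(\widetilde D)=w-\rho w .
\]
Now $t\rho=\rho t^{-1}$, so $t$ acts on $\rho w$ by $\zeta^{-1}$. As $k\ge3$, we
have $\zeta^{-1}\ne\zeta$, and hence $\rho w$ vanishes in $C_\zeta(H)$. Thus
$\Phi_\zeta(\widetilde D)$ is the class of $w$, which completes the proof.
\end{proof}

\begin{remark}
For $k=2$, the expression in Example~\ref{ex:wick} is invariant under $\rho$, so
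$\Phi_{-1}(\widetilde D)=0$. This is consistent with \cite{MSS}, where the
rational abelianization of the Johnson kernel has no component in degree $4$.
\end{remark}

\begin{thebibliography}{AFPRW}

\bibitem[AFPRW]{AFPRW} M. Aprodu, G. Farkas, \c S. Papadima, C. Raicu, and
J. Weyman, \emph{Topological invariants of groups and Koszul modules}, Duke
Math. J. \textbf{171} (2022), 2013--2046.

\bibitem[CEP]{CEP} T. Church, M. Ershov, and A. Putman, \emph{On finite
generation of the Johnson filtrations}, J. Eur. Math. Soc. \textbf{24} (2022),
2875--2914.

\bibitem[Da]{Da} J. Darn\'e, \emph{On the stable Andreadakis problem}, J. Pure
Appl. Algebra \textbf{223} (2019), 5484--5525.

\bibitem[DHP]{DHP} A. Dimca, R. Hain, and \c S. Papadima, \emph{The
abelianization of the Johnson kernel}, J. Eur. Math. Soc. \textbf{16} (2014),
805--822.

\bibitem[DP]{DP} A. Dimca and \c S. Papadima, \emph{Arithmetic group symmetry and
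finiteness properties of Torelli groups}, Ann. of Math. \textbf{177} (2013),
395--423.

\bibitem[Do]{Do} V. Dotsenko, \emph{Stable homology of Lie algebras of
derivations and homotopy invariants of wheeled operads}, Compos. Math.
\textbf{161} (2025).

\bibitem[ES]{ES} N. Enomoto and T. Satoh, \emph{New series in the Johnson
cokernels of the mapping class groups of surfaces}, Algebr. Geom. Topol.
\textbf{14} (2014), 627--669.

\bibitem[EH]{EH} M. Ershov and S. He, \emph{On finiteness properties of the
Johnson filtrations}, Duke Math. J. \textbf{167} (2018), 1713--1759.

\bibitem[Fa]{Fa} G. Farkas, \emph{Syzygies and Koszul modules in geometry},
arXiv:2602.22493.

\bibitem[Jo]{Jo} D. Johnson, \emph{An abelian quotient of the mapping class group
$\mathcal I_g$}, Math. Ann. \textbf{249} (1980), 225--242.

\bibitem[Kat]{Kat} M. Katada, \emph{Stable rational homology of the
IA-automorphism groups of free groups}, arXiv:2207.00920.

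\bibitem[Kaw]{Kaw} N. Kawazumi, \emph{Cohomological aspects of Magnus
expansions}, arXiv:math/0505497.

\bibitem[KM]{KM} N. Kawazumi and S. Morita, \emph{The primary approximation to
the cohomology of the moduli space of curves and cocycles for the stable
characteristic classes}, Math. Res. Lett. \textbf{3} (1996), 629--641.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Formal (non)commutative symplectic
geometry}, The Gelfand Mathematical Seminars, 1990--1992, Birkh\"auser, 1993,
173--187.

\bibitem[Mo]{Mo} S. Morita, \emph{Abelian quotients of subgroups of the mapping
class group of surfaces}, Duke Math. J. \textbf{70} (1993), 699--726.

\bibitem[MSS]{MSS} S. Morita, T. Sakasai, and M. Suzuki, \emph{Torelli group,
Johnson kernel, and invariants of homology spheres}, Quantum Topol. \textbf{11}
(2020), 379--410.

\bibitem[PS04]{PS04} \c S. Papadima and A. I. Suciu, \emph{Chen Lie algebras},
Int. Math. Res. Not. (2004), no.~21, 1057--1086.

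\bibitem[PS12]{PS12} \c S. Papadima and A. I. Suciu, \emph{Homological finiteness
in the Johnson filtration of the automorphism group of a free group}, J. Topol.
\textbf{5} (2012), 909--944.

\bibitem[Pe]{Pe} A. Pettet, \emph{The Johnson homomorphism and the second
cohomology of $\IA_n$}, Algebr. Geom. Topol. \textbf{5} (2005), 725--740.

\bibitem[Sa]{Sa} T. Satoh, \emph{On the lower central series of the
IA-automorphism group of a free group}, J. Pure Appl. Algebra \textbf{216}
(2012), 709--717.

\bibitem[Su]{Su} A. I. Suciu, \emph{Koszul modules, holonomy Lie algebras, and
resonance of groups and CDGAs}, arXiv:2604.24986.

\end{thebibliography}

\end{document}
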